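# Contraction fixed points in polynomial time for every $\ell_p$-norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f:[0,1]^d\to[0,1]^d$ be a black-box map that is nonexpansive in the $\ell_p$-norm. For every fixed real $p\in[1,\infty)$ we give a deterministic algorithm that finds an $\varepsilon$-fixed point of $f$ in time polynomial in $d$ and $\log(1/\varepsilon)$. Such algorithms were known only for even integers $p$ and, very recently, for $p=\infty$. Our result settles all remaining exponents, including $p=1$.

## 1. Introduction

A map $f:[0,1]^d\to[0,1]^d$ is *$\ell_p$-nonexpansive* if $\|f(x)-f(y)\|_p\le\|x-y\|_p$ for all $x,y$. An *$\varepsilon$-fixed point* is a point $x$ with $\|f(x)-x\|_p\le\varepsilon$. The central question is whether one can be found in time $\mathrm{poly}(d,\log(1/\varepsilon))$. Contraction fixed points were one of the problems that motivated the class CLS [DP11]. The case $p=\infty$ contains simple stochastic games, and the case $p=1$ contains ARRIVAL [Has25].

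### Previous results

* **Queries.** Polynomially many queries suffice for $p=\infty$ [CLY25] and for every $p$ [HLSW25]. These algorithms are not time-efficient.
* **Constant dimension.** The $\ell_p$ algorithms of Fearnley, Gordon, Mehta and Savani [FGMS20] are polynomial for constant $d$. For $p\in\{1,\infty\}$ and constant $d$, Chen, Li and Yannakakis [CLY26] improved the time from $O(\log^d(1/\varepsilon))$ to $O(\log^{\lceil d/2\rceil}(1/\varepsilon))$.
* **Even $p$.** Polynomial time is classical for $p=2$ [STW93, HKS99]. Daskalakis, Farina and Zhang [DFZ26] obtained time $\mathrm{poly}(d,p,\log(1/\varepsilon))$ for even integers $p$. Their proof needs $\|x\|_p^p$ to be a polynomial.
* **$p=\infty$.** After subexponential [FH26] and quasi-polynomial [SF26] algorithms, a recent preprint of OpenAI gives polynomial time [OAI26]; see Fearnley's exposition [Fea26].
* **ARRIVAL.** Fan and Kim [FK26] solved ARRIVAL in polynomial time. They use the periodic structure of its particular $\ell_1$-contraction.

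To our knowledge, no polynomial or quasi-polynomial time bound was known for $p=1$, for any other odd $p$, or for any non-integer $p$.

### The new result

A query at a rational point $y$ returns $f(y)$ to any requested number of bits. Time is counted in bit operations.

**Theorem 1.** *Let $1\le p<\infty$, $0<\varepsilon\le1/2$ and $L=\lceil\log_2(8d^2/\varepsilon)\rceil$. An $\varepsilon$-fixed point of an $\ell_p$-nonexpansive self-map of $[0,1]^d$ can be found deterministically*

*(a) in time $\mathrm{poly}(d,L)$, with $O(d^7L^9)$ queries, if $p=1$;*

*(b) in time $(pdL)^{O(q)}$, where $q=p/(p-1)$, if $p>1$.*

*The implied constants are absolute. In particular, the time is $\mathrm{poly}(d,p,\log(1/\varepsilon))$ for all real $p\ge2$.*

If the map is a $(1-c)$-contraction, an $\varepsilon$-fixed point is within $\varepsilon/c$ of the true fixed point. So that point too can be approximated in polynomial time, even for exponentially small $c$. Together with [OAI26], which we do not use, Theorem 1 covers every $p\in[1,\infty]$.

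### Method

Both algorithms keep a list of guesses and, on each axis, a mesh that is fine near the guesses. Each round computes a probability distribution and adds its coordinatewise median to the list. We show that the median either solves the problem or halves the best error so far in some unknown coordinate. A similar way of measuring progress appears in [FK26].

For $p=1$ we construct a distribution with $\mathbb E f(y)\approx\mathbb E y$ that is concentrated on few mesh cells. We follow a homotopy by adding independent random steps to a random point. The path has length roughly linear in the number of cells, but the distribution spreads only by the square root of that length. Carathéodory's theorem keeps the support small, as in the recombination method of Litterer and Lyons [LL12].

For $p>1$ we compute a generalized expected fixed point in the sense of [DFZ26], with piecewise polynomial test functions. The obstacle is that $|t-z_i|^p$ is singular at the unknown fixed point $z$. We remove it with a new many-point inequality for nonexpansive maps. Its coefficients are the expected currents in a random nonlinear electrical network, and they are smooth unless all the points agree in the given coordinate.

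## 2. Progress in one coordinate suffices

Call the input map $f_0$. Put $\gamma=2^{-L}$ and $f=(1-\gamma)f_0$. Then $f$ is a $(1-\gamma)$-contraction of the cube. Let $z$ be its fixed point, and let $F(y)=y-f(y)$. Note that

$$|F_i(y)|\le1,\qquad F_i(y)\le0\ \text{ if }y_i=0,\qquad F_i(y)\ge0\ \text{ if }y_i=1.\tag{1}$$

Fix $\delta=2^{-B}$, where the positive integer $B$ is chosen later. For a finite nonempty set $C\subset[0,1]^d$ define the 1-Lipschitz functions

$$\rho_i(t)=\max\Big\{\delta,\ \min_{c\in C}|t-c_i|\Big\}.$$

Coordinate $i$ is *open* if $\rho_i(z_i)>\delta$. A point $x\in[0,1]^d$ is *useful for $C$* if at least one of the following holds:

* **(U1)** $\|x-z\|_\infty\le\gamma$.
* **(U2)** $|x_i-z_i|\le\rho_i(z_i)/2$ for some open coordinate $i$.

**Lemma 2.** *Start with $C=\{0\}$, and $dB+1$ times add a point that is useful for the current $C$. Evaluate $f_0$ on $C$ to accuracy $\gamma$ in each coordinate. The point with the smallest computed $\ell_\infty$-residual is an $\varepsilon$-fixed point of $f_0$.*

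*Proof.* Each time (U2) holds for coordinate $i$, the distance $\min_{c\in C}|z_i-c_i|$ at least halves. After $B$ such rounds, $i$ is no longer open. So some added point $x$ satisfies (U1), and

$$\|f_0(x)-x\|_p\le2\|x-z\|_p+\|f_0(z)-z\|_p\le3d\gamma.$$

The selected point therefore has $\ell_\infty$-residual at most $3d\gamma+2\gamma$. Its $\ell_p$-residual is at most $5d^2\gamma\le\varepsilon$. ∎

It remains to compute a useful point for a given $C$ with $|C|\le dB+1$.

**The mesh.** Let $P\ge4$ be a power of two. On axis $i$, start with $[0,1]$ and repeatedly bisect any interval $J$ with $|J|>\min_{t\in J}\rho_i(t)/P$. The resulting *cells* $J$ are dyadic intervals satisfying

$$\delta/P\le|J|\le\rho_i(t)/P\qquad\text{for all }t\in J.\tag{2}$$

A bisected interval $J$ is at distance less than $P|J|$ from some $c_i$. For each $c\in C$ and each of the $\log_2(P/\delta)$ possible lengths, there are at most $2P+1$ such intervals. Hence the number of cells on each axis is at most

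$$K=3|C|P\log_2(P/\delta).$$

**Medians.** If $x$ is a coordinatewise median of a random point $y$, then

$$\Pr\big[\,|y_i-z_i|\ge|x_i-z_i|\,\big]\ge1/2\qquad\text{for every }i.\tag{3}$$

We always choose $x_i$ among the values taken by $y_i$.

## 3. The $\ell_1$-norm

Set $B=3L$, so that $\delta=\gamma^3$. Define

$$\ell=\lceil\log_2(32d^2K/\delta)\rceil,\qquad Q=\lceil4\sqrt{dK\ell}\,\rceil,\qquad W=\ell Q.$$

As long as $\log P=O(L)$, we have $K=O(dL^2P)$, $\ell=O(L)$ and $W=O(dL^{5/2}\sqrt P)$. We can therefore fix $P=O(d^2L^5)$ with $P\ge6W$. In particular $W\le K$.

Let $0=h_i(0)<\dots<h_i(K_i)=1$ be the cell endpoints on axis $i$, where $K_i\le K$. Extend $h_i$ to $\mathbb Z$ by the value $0$ on the left and $1$ on the right. For $u\in\mathbb Z^d$ put

$$h(u)=(h_1(u_1),\dots,h_d(u_d)),\qquad V(u)=F(h(u)).$$

A *step* is one of the $2d$ vectors $\pm e_j$. The next lemma says that a single step works at all lattice points, however different the cell lengths are.

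**Lemma 3.** *For every $g\in\mathbb R^d$ there is a step $s$ with $\langle g,s\rangle=-\|g\|_\infty$ and $\langle g,V(u+s)-V(u)\rangle\le0$ for all $u\in\mathbb Z^d$.*

*Proof.* Take any step with $\langle g,s\rangle=-\|g\|_\infty$. For each $u$ we have $h(u+s)-h(u)=\Delta s$ with $\Delta\ge0$. This vector has inner product $-\Delta\|g\|_\infty$ with $g$. By nonexpansiveness, $|\langle g,f(h(u+s))-f(h(u))\rangle|\le\Delta\|g\|_\infty$. ∎

**Lemma 4.** *In time $\mathrm{poly}(d,L)$, with $O(d^3K\ell)$ queries, one can compute a finitely supported distribution $\mu$ on $\mathbb Z^d$ such that, for some $m\in\mathbb R^d$,*

$$\|\mathbb E_\mu V(u)\|_1\le\delta,\qquad\Pr_\mu\big[|u_i-m_i|>W\big]\le\delta\quad\text{for all }i.$$

*Proof.* Put $\lambda_*=\delta/(4dK)$ and $\alpha=\ln(1+1/Q)$. Start with $\lambda=d$ and with $\mu$ the point mass at $0$. While $\lambda>\lambda_*$, do the following.

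1. For each step $s$ compute $r_s=\mathbb E_\mu[V(u+s)+\lambda(u+s)]$. By linear programming, find a distribution $\nu$ on steps that minimizes $\|\mathbb E_\nu r_s\|_1$.
2. Replace $\mu$ by the law of $u+s$, where $u\sim\mu$ and $s\sim\nu$ are independent.
3. Replace $\mu$ by a distribution on at most $4d+1$ of its atoms that preserves the expectations of the $4d$ functions $V_i(u)$, $u_i$ and $(1+1/Q)^{\pm u_i}$. Any basic feasible solution of these linear constraints will do.
4. Round the probabilities down to multiples of $2^{-b}$ and renormalize.
5. Multiply $\lambda$ by $1-1/(16dK)$.

Since $\ln(d/\lambda_*)\le\ell$, there are at most $16dK\ell\le Q^2$ iterations. Each makes $O(d^2)$ queries.

*Precision.* In each iteration, values of $V$ are read once, to $b$ bits. This gives $\ell_1$-error at most $d2^{-b}$. Operation 4 removes mass at most $(4d+1)2^{-b}$, and every atom has $\|V(u)+\lambda u\|_1\le d+dQ^2$. So a suitable $b=O(L)$ ensures two things:

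* After operation 4, $\|\mathbb E_\mu[V+\lambda u]\|_1$ exceeds the exact optimum of operation 1 by at most $\lambda_*/2$.
* Operation 4 multiplies no probability by more than $e^{\alpha^2/2}$.

The rounding also keeps all numbers of polynomial length.

*Invariants.* We show that after $t$ iterations there is an $m\in\mathbb R^d$ with

$$\|\mathbb E_\mu[V(u)+\lambda u]\|_1\le\lambda,\tag{4}$$

$$\mathbb E_\mu\, e^{\pm\alpha(u_i-m_i)}\le e^{t\alpha^2}\quad\text{for all }i.\tag{5}$$

Both hold initially with $m=0$.

To maintain (5), add $\mathbb E_\nu s$ to $m$. By independence and Hoeffding's lemma, operation 2 multiplies the left side by at most $e^{\alpha^2/2}$. Operation 3 preserves it, and operation 4 multiplies it by at most $e^{\alpha^2/2}$. This proves (5).

We have $t\alpha^2\le1$ and $e^{\alpha Q}\ge2$. So (5), with Markov's and Jensen's inequalities, gives

$$\Pr_\mu\big[|u_i-m_i|>W\big]\le2e\,2^{-\ell}\le\lambda_*,\qquad|\mathbb E_\mu u_i-m_i|\le1/\alpha\le W.\tag{6}$$

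Now assume (4) at the start of an iteration. For any $g$, the step $s$ from Lemma 3 satisfies

$$\langle g,r_s\rangle\le\langle g,\mathbb E_\mu[V+\lambda u]\rangle-\lambda\|g\|_\infty\le0.$$

Thus no hyperplane strictly separates $0$ from the vectors $r_s$, and the exact optimum in operation 1 is $0$. After operation 4 we therefore have

$$\|\mathbb E_\mu[V+\lambda u]\|_1\le\lambda/2.\tag{7}$$

Suppose that $m_i>K+W$ at this point. By (6) and (1), $\mathbb Eu_i>K$ and $\mathbb EV_i\ge-\lambda_*$. Then $\mathbb E[V_i+\lambda u_i]>\lambda(K-1)$, contradicting (7). The case $m_i<-K-W$ is excluded in the same way. Hence $|\mathbb Eu_i|\le K+2W\le3K$.

Operation 5 thus changes $\mathbb E[V+\lambda u]$ by at most $3\lambda/16$ in $\ell_1$-norm. The new norm is at most $11\lambda/16$, which is less than the new value of $\lambda$. This proves (4).

At termination, $\|\mathbb EV\|_1\le\lambda_*(1+3dK)\le\delta$. The tail bound follows from (6). ∎

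**Proof of Theorem 1(a).** Take $\mu$ from Lemma 4. Let $y=h(u)$ with $u\sim\mu$, and let $x$ be a coordinatewise median of $y$. We show that $x$ is useful.

The interval $J_i=[h_i(\lceil m_i-W\rceil),\,h_i(\lfloor m_i+W\rfloor)]$ is a point or a union of at most $2W$ cells. It contains $y_i$ with probability at least $1-\delta$, so it contains $x_i$. If it also contains $z_i$, then (2) gives

$$|J_i|\le\frac{2W}{P}\big(\rho_i(z_i)+|J_i|\big),\qquad\text{so}\qquad|J_i|\le\rho_i(z_i)/2.$$

If this happens for an open coordinate, (U2) holds.

Otherwise, for every $i$, either $z_i\notin J_i$, or $z_i\in J_i$ and $|J_i|\le\delta/2$. In both cases there is a sign $\sigma_i\in\{\pm1\}$ with $|t-z_i|\le\sigma_i(t-z_i)+\delta$ for all $t\in J_i$. Consequently

$$\begin{aligned}\mathbb E\|y-z\|_1&\le\langle\sigma,\mathbb E[y-z]\rangle+3d\delta\\&\le\|\mathbb EF(y)\|_1+\mathbb E\|f(y)-z\|_1+3d\delta\\&\le(1-\gamma)\,\mathbb E\|y-z\|_1+4d\delta.\end{aligned}$$

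By (3), $\|x-z\|_\infty\le8d\delta/\gamma=8d\gamma^2\le\gamma$, which is (U1).

Lemma 2 uses $O(dL)$ rounds, each with $O(d^3K\ell)=O(d^6L^8)$ queries and polynomial time. ∎

## 4. The $\ell_p$-norm for $1<p<\infty$

For $t=(t_0,\dots,t_{n-1})\in\mathbb R^n$ write $D(t)=\max_at_a-\min_at_a$. The following inequality is proved in Section 5. It is used only in the analysis.

**Proposition 5.** *Let $n\ge300$ and $k=n^4$. There are functions $g_0,\dots,g_{n-1}:\mathbb R^n\to\mathbb R$ with these properties.*

*(i) For all $y^0,\dots,y^{n-1}\in[0,1]^d$,*

$$\sum_{a=0}^{n-1}\sum_{i=1}^dF_i(y^a)\,g_a(y_i^0,\dots,y_i^{n-1})\ \ge\ \gamma\,n^{-5p}\,\|y^1-y^0\|_p^p.$$

*(ii) $|g_a(t)|\le D(t)^{p-1}$.*

*(iii) Where $0<D(t)\le1$, the function $g_a$ is $k$ times continuously differentiable in $t_a$, and*

$$\big|\partial^kg_a/\partial t_a^k\big|\le\big(n^{21q}/D(t)\big)^k.$$

**Parameters.** Choose integers $n\ge300$ and $B$, and a power of two $P$, such that, with $k=n^4$,

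$$2^n\ge12d\,n^{5p+1}\gamma^{-p-1},\qquad B\ge qk^2,\qquad P\ge6n^{21q}.\tag{8}$$

We can take $n=O(p(L+\log p))$, $B=O(qn^8)$ and $P=n^{O(q)}$. The algorithm depends on $p$ only through (8), so it needs only upper bounds on $p$ and $q$.

**Test functions.** Put $k$ equally spaced nodes in each cell, including its endpoints. For a node $\xi$ on axis $i$, let $b_{i,\xi}$ be the continuous function that is a polynomial of degree less than $k$ on each cell, equals $1$ at $\xi$, and vanishes at all other nodes. There are $N\le dKk$ such functions.

By Lagrange's formula and (2), any combination $\sum_\xi c_\xi b_{i,\xi}$ with $|c_\xi|\le1$ is bounded by $k^k$ and has Lipschitz constant at most $k^{k+1}P/\delta$.

The next lemma is the separable expected fixed point theorem of [DFZ26], which rests on the ellipsoid technique of [PR08]. We include a proof for our model.

**Lemma 6.** *In time $\mathrm{poly}(N,B,\log P)$ one can compute a finitely supported distribution $\mu$ on $[0,1]^d$ with*

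$$\sum_{i,\xi}\big|\mathbb E_\mu[F_i(y)\,b_{i,\xi}(y_i)]\big|\le2^{-n}.$$

*Its atoms have polynomial bit length, with a bound independent of $C$.*

*Proof.* Let $\eta=2^{-n}/5$ and $v(y)=(F_i(y)b_{i,\xi}(y_i))_{i,\xi}\in\mathbb R^N$. One query gives a rational $\tilde v(y)$ with $\|\tilde v(y)-v(y)\|_1\le\eta$. Its $\ell_1$-norm is at most $R=dk^k+1$.

Given $c\in[-1,1]^N$, let $G_i=\sum_\xi c_{i,\xi}b_{i,\xi}$, and choose a point $y$ as follows.

* If $G_i(0)\ge0$, set $y_i=0$.
* Otherwise, if $G_i(1)\le0$, set $y_i=1$.
* Otherwise, find by bisection a dyadic $y_i$ with $|G_i(y_i)|\le\eta/d$.

By (1), $\langle c,v(y)\rangle=\sum_iF_i(y)G_i(y_i)\le\eta$. So $c$ violates the inequality $\langle\,\cdot\,,\tilde v(y)\rangle\ge3\eta$.

Run the ellipsoid method [GLS88, Ch. 3] on $[-1,1]^N$ with these cuts. After polynomially many iterations, the cuts found define a subset of the cube of volume less than $(\eta/R)^N$. Let $Y$ be the set of points queried.

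No $c\in[-1,1]^N$ has $\langle c,\tilde v(y)\rangle\ge4\eta$ for all $y\in Y$, since the subset would then contain a cube of side $\eta/R$. By the minimax theorem, some distribution $\mu$ on $Y$ has $\|\mathbb E_\mu\tilde v\|_1\le4\eta$. Linear programming finds it, and $\|\mathbb E_\mu v\|_1\le5\eta$. ∎

**Proof of Theorem 1(b).** Let $x$ be a coordinatewise median of the distribution $\mu$ from Lemma 6. We assume that (U2) fails and prove (U1). The theorem then follows from Lemma 2, because $B$, $P$ and $N$ are all $(pdL)^{O(q)}$.

Let $y^0=z$, and let $y^1,\dots,y^{n-1}$ be independent samples from $\mu$. We bound the expectation of each term in Proposition 5(i). The terms with $a=0$ vanish because $F(z)=0$.

Fix $a\ge1$ and $i$, and condition on all samples except $y^a$. View $g_a(y^0_i,\dots,y^{n-1}_i)$ and $D(y^0_i,\dots,y^{n-1}_i)$ as functions $g(t)$ and $D(t)$ of $t=y_i^a\in[0,1]$. Since $y^0=z$,

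$$\rho_i(t)\le\rho_i(z_i)+D(t).\tag{9}$$

Let $\hat g=\sum_\xi g(\xi)b_{i,\xi}$ be the interpolant of $g$. Suppose that $\rho_i\le3D$ throughout a cell $J$. Then the interpolation remainder formula, (2) and property (iii) give

$$\max_J|g-\hat g|\le|J|^k\max_J|g^{(k)}|\le(3n^{21q}/P)^k\le2^{-k}.\tag{10}$$

*Case 1: $i$ is open.* By (3) and the failure of (U2), each sample has $|y_i-z_i|>\rho_i(z_i)/2$ with probability at least $1/2$. Except with probability $2^{2-n}$, one of the $n-2$ conditioned samples does. Then $D(t)>\rho_i(z_i)/2$ for every $t$. By (9), the bound (10) holds on every cell.

*Case 2: $i$ is not open.* Now (9) reads $\rho_i\le\delta+D$. So (10) holds on each cell where $D\ge\delta$ throughout. Any other cell has length at most $2\delta/P$, so $D\le2\delta$ on it. On such a cell, (ii) and (8) give $|g|\le(2\delta)^{p-1}\le2^{-k^2}$. Hence $|g-\hat g|\le(1+k^k)2^{-k^2}\le2^{-k}$ there too.

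In both cases $\|g-\hat g\|_\infty\le2^{-k}$, except with probability at most $2^{2-n}$. When this bound holds, Lemma 6 and $|g|\le1$ give

$$\big|\mathbb E_\mu[F_i(y)g(y_i)]\big|\le2^{-n}+2^{-k}.$$

In the exceptional event this quantity is at most $1$. So each term in (i) has expectation at most $6\cdot2^{-n}$, and

$$\gamma\,n^{-5p}\,\mathbb E_\mu\|y-z\|_p^p\le6dn\,2^{-n}.$$

By (3) and (8), $|x_i-z_i|^p\le2\,\mathbb E_\mu\|y-z\|_p^p\le\gamma^p$ for every $i$. This is (U1). ∎

## 5. Proof of Proposition 5

Let $\psi(t)=\operatorname{sgn}(t)|t|^{p-1}$, applied coordinatewise to vectors. Since $\|\psi(u)\|_q=\|u\|_p^{p-1}$, Hölder's inequality gives

$$\langle F(y)-F(y'),\psi(y-y')\rangle\ge\gamma\|y-y'\|_p^p.\tag{11}$$

We will sum (11) over the edges of a network, arranged so that the values of $F$ at all auxiliary points cancel.

### 5.1 The network

The vertices are the $n^3$ pairs $(a,j)$ with $0\le a<n$ and $0\le j<n^2$. We call $a$ the *wire* and $j$ the *position*.

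* *Strong edges*, of weight $w_e=1$, join $(a,j)$ to $(a,j+1)$.
* *Weak edges* join $(a,j)$ to $(j\bmod n,\,j)$ whenever $a\ne j\bmod n$. Their weight is $w_e=\kappa:=n^{-3}(16n^3)^{1-p}$.
* The *terminal* of wire $a$ is $o_a=(a,\,a(n+1))$.

The graph is connected, and its edge set $E$ has size at most $2n^3$. Orient the edges arbitrarily.

Given terminal values $t\in\mathbb R^n$ and edge lengths $r\in(0,\infty)^E$, let the *potential* $\varphi$ minimize

$$\sum_{e=(u,v)}w_er_e^{1-p}|\varphi_u-\varphi_v|^p\qquad\text{subject to }\varphi_{o_a}=t_a\text{ for all }a.$$

The objective is coercive and strictly convex in the free variables, so $\varphi$ exists and is unique. Truncation does not increase the objective, so all values of $\varphi$ lie in $[\min_at_a,\max_at_a]$.

The *slope* of $e=(u,v)$ is $s_e=(\varphi_u-\varphi_v)/r_e$, and its *current* from $u$ to $v$ is $w_e\psi(s_e)$. The first-order conditions characterize $\varphi$. They are Kirchhoff's law: the net current out of every non-terminal is zero. Write $s(t,r)$ for the slope vector and $I_a(t,r)$ for the net current out of $o_a$. Note that $I_a$ is determined by the slopes.

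Let $\beta$ be the density of the mean of $k+2$ independent uniform variables on $[2,3]$. It is a convolution of $k+2$ box densities of height $k+2$. Hence it is $C^k$, and

$$\|\beta^{(j)}\|_\infty\le(k+2)(2k+4)^j\qquad(0\le j\le k).\tag{12}$$

Define

$$g_a(t)=\int_{[2,3]^E}I_a(t,r)\prod_e\beta(r_e)\,dr.$$

### 5.2 Properties (i) and (ii)

Fix $r\in[2,3]^E$. Solve the network once for each coordinate $i$, with terminal values $(y_i^0,\dots,y_i^{n-1})$. This assigns to each vertex $v$ a point $x^v\in[0,1]^d$. By Kirchhoff's law and (11),

$$\begin{aligned}\sum_{a,i}F_i(y^a)\,I_a\big((y_i^0,\dots,y_i^{n-1}),r\big)&=\sum_{e=(u,v)}w_er_e^{1-p}\big\langle F(x^u)-F(x^v),\psi(x^u-x^v)\big\rangle\\&\ge\gamma\sum_{e=(u,v)}w_er_e^{1-p}\|x^u-x^v\|_p^p.\end{aligned}$$

A path of $n+2\le2n$ edges joins $o_0$ to $o_1$. One of its edges has $\|x^u-x^v\|_p\ge\|y^1-y^0\|_p/(2n)$. Moreover,

$$\kappa\,3^{1-p}(2n)^{-p}\ge(96n^4)^{-p}\ge n^{-5p}.$$

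Averaging over $r$ proves (i).

From now on let $U=[1,4]^E$ and $D=D(t)$. For $r\in U$ every slope has $|s_e|\le D$. So the absolute currents on all weak edges sum to at most

$$n^3\kappa D^{p-1}=\big(D/(16n^3)\big)^{p-1}.\tag{13}$$

By Kirchhoff's law, $I_a$ is the net current leaving wire $a$ through weak edges. Thus $|I_a(t,r)|\le D^{p-1}$ for all $r\in U$, which proves (ii).

### 5.3 Two facts about slopes

Put $\theta=n^{-5q}$. The graph was designed for the following lemma.

**Lemma 7.** *Let $D>0$ and $r\in U$. Every path between two distinct terminals contains an edge with $|s_e|\ge\theta D$.*

*Proof.* A strong edge splits its wire into two parts, one of which has no terminal. Kirchhoff's law on that part and (13) give $|s_e|\le D/(16n^3)$. A wire has fewer than $n^2$ edges, each of length at most $4$. So all potentials on wire $a$ are within $D/(4n)$ of $t_a$.

The sorted terminal values have a gap of at least $D/n$. It divides the wires into two nonempty groups. Every weak edge between the groups has potential difference at least $D/(2n)$, and hence $|s_e|\ge D/(8n)\ge\theta D$.

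Suppose that a simple path between two terminals has $|s_e|<\theta D$ on all its edges. Then it stays within one group. Choose a wire $b$ in the other group. At least $n$ consecutive positions lie strictly between the positions of the two terminals. So the path has an interior vertex $(c,j)$ with $j\equiv b\pmod n$ and $c\ne b$.

This vertex is not a terminal, because the position of $o_c$ is congruent to $c$ modulo $n$. It has exactly three edges: two strong edges, and a weak edge to wire $b$. The path must use both strong edges. Kirchhoff's law at this vertex gives

$$\kappa\,\big(D/(8n)\big)^{p-1}<2(\theta D)^{p-1}.$$

That is, $\theta>(2n^3)^{-1/(p-1)}/(128n^4)\ge n^{-5q}$, a contradiction. ∎

**Lemma 8.** *For $r,r'\in U$ we have $\|s(t,r')-s(t,r)\|_\infty\le3n^3D\,\|r'-r\|_\infty$.*

*Proof.* Let $\varphi,\varphi'$ be the two potentials and $s,s'$ their slopes. The difference $\zeta=\varphi'-\varphi$ vanishes at the terminals.

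For $0\le c<\max\zeta$, the set $\{v:\zeta_v>c\}$ is nonempty and has no terminal. Its net outflow is zero under both potentials. Since $\psi$ is strictly increasing, some boundary edge $e=(u,v)$, oriented outward, has $s'_e\le s_e$. For that edge,

$$\zeta_u-\zeta_v=r'_es'_e-r_es_e\le(r'_e-r_e)s_e\le D\|r'-r\|_\infty.$$

Hence consecutive nonnegative values of $\zeta$ differ by at most $D\|r'-r\|_\infty$. The same holds for $-\zeta$, so $\|\zeta\|_\infty\le n^3D\|r'-r\|_\infty$. Finally, as all lengths are at least $1$,

$$|s'_e-s_e|\le2\|\zeta\|_\infty+D|r'_e-r_e|.\qquad∎$$

### 5.4 Property (iii)

We compensate for a change in $t_a$ by changing edge lengths so that every slope stays the same. Derivatives in $t_a$ then fall on the smooth density of the lengths.

Fix $a$ and $t$ with $0<D=D(t)\le1$. Put

$$\sigma=\frac{\theta D}{2},\qquad\Gamma=\frac{3n^3D}{\sigma^2}=\frac{12n^3}{\theta^2D}.$$

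Let $|\tau|<1/\Gamma$, and let $t^\tau$ be $t$ with $\tau$ added to $t_a$. Then $|\tau|<\sigma$ and $D(t^\tau)\ge D/2$.

For a slope vector $s$, let $S(s)$ be the set of vertices reachable from $o_a$ along edges with $|s_e|<\sigma$. Define $X(s)\in\mathbb R^E$ by

$$X(s)_e=\frac{\mathbf 1_{S(s)}(u)-\mathbf 1_{S(s)}(v)}{s_e}$$

on boundary edges $e=(u,v)$ of $S(s)$, and $X(s)_e=0$ on all other edges. Boundary edges have $|s_e|\ge\sigma$, so $\|X(s)\|_\infty\le1/\sigma$. For $r\in U$ set

$$\Theta_\tau(r)=r+\tau X(s(t,r)).$$

All entries of this vector are positive.

**Slopes are preserved.** Let $s=s(t,r)$, with potential $\varphi$. By Lemma 7, $o_a$ is the only terminal in $S(s)$. So $\varphi+\tau\mathbf 1_{S(s)}$ has terminal values $t^\tau$. With lengths $\Theta_\tau(r)$ its slopes are exactly $s$, so it satisfies Kirchhoff's law. Therefore

$$s(t^\tau,\Theta_\tau(r))=s(t,r),\qquad I_a(t^\tau,\Theta_\tau(r))=I_a(t,r).\tag{14}$$

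**$\Theta_\tau$ is injective on $U$.** By (14), $\Theta_\tau(r)$ determines $s(t,r)$. It therefore determines $X(s(t,r))$, and hence $r$.

**Its image contains $[2,3]^E$.** Given $r'\in[2,3]^E$, put $s'=s(t^\tau,r')$ and $r=r'-\tau X(s')\in U$. Since $\theta D(t^\tau)\ge\sigma$, Lemma 7 again shows that $o_a$ is the only terminal in $S(s')$. The argument for (14), with shift $-\tau$, gives $s(t,r)=s'$. Hence $\Theta_\tau(r)=r'$.

**Its Jacobian.** Partition $U$ into finitely many Borel sets according to the value $S$ of $S(s(t,r))$. On each part, $X(s(t,r))$ agrees with the map $X^S:U\to\mathbb R^E$ given by

$$X^S(r)_e=\big(\mathbf 1_S(u)-\mathbf 1_S(v)\big)\,\chi(s_e(t,r)),\qquad\chi(x)=\frac{x}{\max(x^2,\sigma^2)}.$$

The function $\chi$ is $\sigma^{-2}$-Lipschitz. By Lemma 8, $X^S$ is $\Gamma$-Lipschitz in the sup-norm. It is thus differentiable almost everywhere, and the complex eigenvalues $\omega_1(r),\dots,\omega_{|E|}(r)$ of its derivative have modulus at most $\Gamma$. The Jacobian determinant of $r\mapsto r+\tau X^S(r)$ is $\prod_j(1+\tau\omega_j(r))$. It is real, equals $1$ at $\tau=0$, and is nonzero for $|\tau|<1/\Gamma$. So it is positive.

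**Change of variables.** The area formula [EG92, §3.3] states that if a Lipschitz map $\Theta$ is injective on a bounded Borel set $A$, then $\int_{\Theta(A)}\Phi=\int_A(\Phi\circ\Theta)\,|\det\Theta'|$ for every bounded Borel function $\Phi$. Applying it on each part and using (14), we get

$$g_a(t^\tau)=\int_UI_a(t,r)\ \prod_e\beta\big(r_e+\tau X(s(t,r))_e\big)\ \prod_{j=1}^{|E|}\big(1+\tau\omega_j(r)\big)\,dr.$$

Only the $2|E|$ factors in the two products depend on $\tau$. Each is $C^k$ in $\tau$. By (12) and $1/\sigma\le\Gamma$, its $j$-th derivative has modulus at most $(k+2)(3k\Gamma)^j$ for $0\le j\le k$. Also $|I_a|\le1$, and $U$ has volume $3^{|E|}$. We may therefore differentiate $k$ times under the integral, and Leibniz's rule gives

$$\Big|\frac{\partial^kg_a}{\partial t_a^k}(t)\Big|\le\big(3(k+2)^2\big)^{|E|}\,\big(6|E|k\Gamma\big)^k.$$

Since $|E|\le2n^3$, $k=n^4$ and $n\ge300$, the first factor is at most $2^k$. Finally,

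$$12|E|k\Gamma\le\frac{288\,n^{10}}{\theta^2D}\le\frac{n^{11+10q}}{D}\le\frac{n^{21q}}{D}.$$

This proves (iii), and completes the proofs of Proposition 5 and Theorem 1. ∎

## 6. An application, and what remains open

The algorithm of [FK26] treats a single token and explicitly listed periodic routing rules. Theorem 1(a) removes both restrictions.

Consider a network with $d$ vertices and some additional sinks. Vertex $v$ starts with $a_v$ tokens and has an arbitrary infinite sequence of successors. Its $j$-th departing token goes to its $j$-th successor. In each round, every token not at a sink moves once. An oracle returns the vector $R_v(j)\in\mathbb N^d$ that counts how many of the first $j$ departures from $v$ go to each non-sink vertex.

**Corollary 9.** *Given a bound $M$ on the total number of moves before all tokens reach sinks, the exact number of departures from every vertex can be computed in time $\mathrm{poly}(d,\log M)$.*

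*Proof.* We use the discounting argument of [Has25, FK26]. Interpolate each $R_v$ linearly and put $H(x)=a+\sum_vR_v(x_v)$. This map is order-preserving and $\ell_1$-nonexpansive. The iterate $H^t(0)$ counts the departures in the first $t$ rounds. So the desired integer vector is $u=H^M(0)=H(u)$, and $\|u\|_1\le M$.

Let $c=1/(8M^2)$ and $G=\min\{M,(1-c)H\}$, taken coordinatewise. Then $G$ is a $(1-c)$-contraction of $[0,M]^d$. By monotonicity, its fixed point $x^*$ satisfies $G^M(0)\le x^*\le u$. Induction gives $\|H^t(0)-G^t(0)\|_1\le tcM$. Hence $\|u-x^*\|_1\le1/8$. Approximate $x^*$ to within $1/8$ by Theorem 1(a), and round. ∎

We have not optimized the exponents, and for small constant $d$ the $\ell_1$ algorithm of [CLY26] remains faster. Like [CLY26], we treat the promise problem on the cube. For even $p$, [DFZ26] also handles general convex domains and finds violations of the promise, and we do not claim these extensions for other $p$. It also remains open whether the exponent in Theorem 1(b) can be kept bounded as $p\downarrow1$, and whether polynomial time is possible for an arbitrary norm.
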